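\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Tr}{\mathop{\mathrm{Tr}}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bepr}{\noindent{\bf Proof. }}
\newcommand{\enpr}{\hfill \rule{.5em}{.5em}\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{The Bell threshold of a noisy maximally entangled state}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much white noise a maximally entangled state of large local
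dimension $n$ can bear before it stops violating Bell inequalities. The
critical visibility is $(2+o(1))(\log n)/n$, both for projective and for
general measurements. It was previously known only to lie between constant
multiples of $(\log n)/n$ and $(\log n)^2/n$. The proof attaches to a local
hidden variable model a probability measure on the complex plane, which is
identified through its one-dimensional projections, as is the
numerical measure of Gallay and Serre. Above the threshold, the quantum
correlations would force this measure to have a negative density near the
origin. Below the threshold, we build a local model by moving along the fibers
of a numerical map. We also show that the largest Bell violation of the
maximally entangled state is of order exactly $n/\log n$.
\end{abstract}

\section{Introduction}\label{s:intro}

Given an integer $n \ge 2$ and a number $\eta \in [0,1]$, the {\em isotropic
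state} of visibility $\eta$ is the density matrix on $\C^n\otimes\C^n$
\[
  \rho_\eta \,=\, \eta\,\psi\psi^* + \frac{1-\eta}{n^2}\,I~, \qquad
  \psi \,=\, \frac{1}{\sqrt n}\sum_{k=1}^n e_k\otimes e_k~.
\]
A {\em measurement} (or POVM) is a finite family $M = (M_i)$ of positive
semidefinite $n\times n$ matrices whose sum is $I$. It is {\em projective} if
all $M_i$ are projections. When two observers share $\rho_\eta$ and perform
$M$ and the transpose of $N$, they obtain the outcomes $i,j$ with probability
\begin{equation}\label{def:P}
  P_\eta(i,j|M,N) \,=\, \frac{\eta}{n}\Tr(M_iN_j)
  + \frac{1-\eta}{n^2}\Tr(M_i)\Tr(N_j)~.
\end{equation}
A collection of probabilities $P(i,j|M,N)$, where $M,N$ range over finite
sets, is {\em local} if
\begin{equation}\label{def:local}
  P(i,j|M,N) \,=\, \E\bigl[f_\omega(i|M)\,f'_\omega(j|N)\bigr]
\end{equation}
for some random variable $\omega$ and some probability distributions
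$f_\omega(\cdot|M)$, $f'_\omega(\cdot|N)$. The local collections form a
polytope, and the linear inequalities that hold on it are the {\em Bell
inequalities}. We denote by $\eta_n^\gen$ the largest $\eta$ for which
$P_\eta$ is local on all finite sets of measurements, and by $\eta_n^\proj$
the analogous quantity for projective measurements. Clearly
$\eta_n^\gen \le \eta_n^\proj$, and locality persists below these thresholds
by convexity.

That entangled states may be local was discovered by Werner \cite{Wer}. For
isotropic states of arbitrary dimension, the problem of locating the threshold
was taken up by Almeida, Pironio, Barrett, T\'oth and Ac\'in \cite{APB}. The
known results are of three kinds.

\smallskip\noindent{\bf 1.} ({\em Qubits}) The number $1/\eta_2^\proj$ is the
Grothendieck constant of order three \cite{AGT}. A closed formula for every
$n$ is thus hardly to be expected, and one asks for the behavior as
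$n \to \infty$.

\smallskip\noindent{\bf 2.} ({\em Local models}) It is proved in
\cite{APB,WJD} that
\begin{equation}\label{eq:steer}
  \eta_n^\proj \,\ge\, \frac{1}{n-1}\sum_{k=2}^n\frac1k \,\sim\,
  \frac{\log n}{n}~.
\end{equation}
In these models one observer simply measures a hidden quantum state. The
right-hand side is optimal within this class \cite{WJD}, and above it the
state is called {\em steerable}. For general measurements, \cite{APB} gave a
bound of order $1/n$, which Kotowski and Oszmaniec \cite{KO} raised to
$c(\log n)/n$ with a small constant $c>0$. For the companion family of Werner
states, the steering threshold under general measurements was recently found
by Zhang and Chen \cite{ZC}.

\smallskip\noindent{\bf 3.} ({\em Bell inequalities}) Let $LV_n$ be the
supremum of $|B(P_1)|$ over all finite sets of measurements and all real
linear functionals $B$ such that $|B| \le 1$ on the local polytope. Using the
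game of Khot and Vishnoi \cite{KV}, Buhrman, Regev, Scarpa and de Wolf
\cite{BRSW} proved that $LV_n \ge cn/(\log n)^2$, and asked whether the
logarithms can be removed. Palazuelos \cite{Pal} showed that
$LV_n \le Cn/\sqrt{\log n}$, and the model of \cite{KO} improves this to
$Cn/\log n$. It is also observed in \cite{Pal} that the same game gives
$\eta_n^\proj \le C(\log n)^2/n$.

\smallskip
To our knowledge, these were the best available bounds, so that a factor
$\log n$ was missing in both problems. We close the two gaps, and for the
threshold we also find the constant. Our main result, which combines
Theorems~\ref{th:local} and \ref{th:nonlocal}, is
\begin{equation}\label{eq:main}
  \lim_{n\to\infty}\frac{n\,\eta_n^\gen}{\log n} \,=\,
  \lim_{n\to\infty}\frac{n\,\eta_n^\proj}{\log n} \,=\, 2~,
\end{equation}
where $\log$ is the natural logarithm. The Bell threshold is therefore
asymptotically twice the steering threshold \eqref{eq:steer}, and general
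measurements bring no advantage at leading order. It follows that any state
whose fidelity with $\psi$ exceeds $(2+\epsilon)(\log n)/n$ violates a Bell
inequality if $n$ is large (Corollary~\ref{cor:fid}). In
Proposition~\ref{prop:LV} we exhibit an explicit inequality which shows that
$LV_n$ is of order $n/\log n$.

Our approach has a parallel in the work of Gallay and Serre \cite{GS} on the {\em
numerical measure} of a matrix $A$, which is the law of the complex number
$\langle AX,X\rangle$ for a uniformly distributed unit vector $X$. Their key
idea is that the projections $\Re(e^{-i\theta}\langle AX,X\rangle)$ of this
planar law can be computed one angle at a time, and that the law is then
recovered by inverting the Radon transformation. They also note that different
matrices may have the same numerical measure. In our setting the vector $X = (x,y)$ collects
the answers of the two observers, and $A$ is the nilpotent matrix for which
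$\langle AX,X\rangle = \langle y,x\rangle$. The correlations depend on $X$
only through $|X|$ and $\langle AX,X\rangle$. This leaves us free to share the
length of $X$ equally between the observers, which gains the factor $2$ over
\eqref{eq:steer}. Conversely, we show that the correlations of any local model
determine asymptotically the projections of a {\em positive} measure on $\C$.
For the isotropic state the inversion is explicit, and positivity fails
exactly at the threshold \eqref{eq:main}.

Section~\ref{s:general} collects the Gaussian identities we need, and the
local model is built in Section~\ref{s:model}. The converse takes more work.
In Section~\ref{s:regular} we decompose any measure with bounded Gaussian
density into pieces whose moments nearly obey Wick's rule. The planar measure
is constructed for such pieces in Section~\ref{s:Radon}, and the Bell
inequalities are derived in Section~\ref{s:Bell}. Some remaining questions are
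listed in Section~\ref{s:persp}.

\section{General properties of Gaussian correlations}\label{s:general}

We write $\langle x,y\rangle = y^*x$ and $x\cdot y = \Re\langle x,y\rangle$
for $x,y \in \C^k \simeq \R^{2k}$. The letter $\gamma$ denotes the Gaussian
measure with density $(2\pi)^{-k}e^{-|x|^2/2}$. The facts on Wiener chaos
used below can be found in \cite{Jan}.

\subsection{Mehler's kernel and the numerical map}

Let $g,g'$ be independent with law $\gamma$. For $s \in \C$ with $|s|<1$, we
put $g_s = sg + \sqrt{1-|s|^2}\,g'$. The density of $(g,g_s)$ with respect to
$\gamma\otimes\gamma$ is Mehler's kernel
\begin{equation}\label{def:Mehler}
  \KK_s(x,y) \,=\, \frac{1}{(1-|s|^2)^k}\,\exp\Bigl(
  \frac{2\Re(\bar s\langle y,x\rangle) - |s|^2(|x|^2+|y|^2)}{2(1-|s|^2)}\Bigr)~.
\end{equation}
It satisfies
\begin{equation}\label{eq:semi}
  \int \KK_s(x,w)\KK_{s'}(w,y)\dd\gamma(w) \,=\, \KK_{ss'}(x,y)~, \qquad
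  \KK_s(x,y) \,\le\, \frac{e^{|x|^2/2}}{(1-|s|^2)^k}~,
\end{equation}
and it is symmetric when $s$ is real. As announced, it depends on $X = (x,y)$
only through $|X|^2$ and $\langle AX,X\rangle = \langle y,x\rangle$, where
$A = \bigl(\begin{smallmatrix} 0 & I\\ 0 & 0\end{smallmatrix}\bigr)$.

If $\mu,\nu$ are probability measures with bounded densities with respect to
$\gamma$, their {\em correlation function} is
\[
  K_{\mu\nu}(s) \,=\, \iint \KK_s(x,y)\dd\mu(x)\dd\nu(y)~, \qquad |s|<1~.
\]
This is a smooth function of $s \in \C \simeq \R^2$, and each of its
derivatives at the origin is the integral of a polynomial against
$\mu\otimes\nu$. Replacing $s$ with $e^{i\theta}s$ amounts to replacing $\mu$
with its image under $x \mapsto e^{i\theta}x$.

\subsection{The Hermite expansion}

Let $\PP_j$ be the space of real homogeneous polynomials of degree $j$ in
$z \in \R^{2k}$. We identify $P \in \PP_j$ with the symmetric tensor $T$ such
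that $P(z) = T\cdot z^{\otimes j}$, and we write $(P|P')$ and $\|P\|$ for the
Euclidean scalar product and norm of tensors. Symmetrization is an orthogonal
projection, so that $\|PP'\| \le \|P\|\,\|P'\|$. For matrices too, $\|\cdot\|$
is the Hilbert--Schmidt norm, and $\|\cdot\|_\op$ is the operator norm. If $F$
is a power series in $z$, we denote by $F_j \in \PP_j$ its part of degree $j$.
We define the formal series
\begin{equation}\label{def:pair}
  [F,F']_s \,=\, \sum_{j\ge0} j!\,s^j\,(F_j|F'_j) \,=\,
  e^{s\,\nabla_z\cdot\nabla_w}F(z)F'(w)\Big|_{z=w=0}~.
\end{equation}

Let $H(x) = e^{z\cdot x - |z|^2/2}$ and $F_\mu = \int H(x)\dd\mu(x)$. Mehler's
formula reads
\begin{equation}\label{eq:Hermite}
  K_{\mu\nu}(s) \,=\, [F_\mu,F_\nu]_s~, \qquad -1<s<1~.
\end{equation}
For $P \in \PP_j$, the function $x \mapsto (H_j(x)|P)$ lies in the $j$-th
Wiener chaos, and Nelson's hypercontractive inequality gives
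\begin{equation}\label{eq:Nelson}
  \|(H_j|P)\|_{L^p(\gamma)} \,\le\, p^{j/2}\|P\|~, \qquad p \ge 2~.
\end{equation}
If $\mu \le e^r\gamma$ with $r \ge 2$, then
$\|\cdot\|_{L^1(\mu)} \le e\|\cdot\|_{L^r(\gamma)}$, hence
\begin{equation}\label{eq:crude}
  \|(F_\mu)_j\| \,\le\, e\,r^{j/2}~.
\end{equation}

\section{The local model}\label{s:model}

This section is devoted to the lower bound in \eqref{eq:main}.

\begin{thm}\label{th:local}
One has $\liminf_{n\to\infty} n\,\eta_n^\gen/\log n \ge 2$.
\end{thm}

We fix finite sets of measurements for both observers. All estimates below are
independent of this choice. After splitting outcomes, we may assume that
$M_i = np_i\,u_iu_i^*$ and $N_j = nq_j\,v_jv_j^*$, where $u_i,v_j$ are unit
vectors and $p,q$ are probability vectors. Then
\begin{equation}\label{eq:target}
  P_\eta(i,j|M,N) \,=\, p_iq_j\Bigl(1 + \eta n\Bigl(t_{ij}-\frac1n\Bigr)\Bigr)~,
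  \qquad t_{ij} = |\langle u_i,v_j\rangle|^2~.
\end{equation}

\subsection{Small perturbations}

We consider real arrays $E = (E_{ij})$ whose rows are indexed by the pairs
$(M,i)$ and whose columns are indexed by the pairs $(N,j)$. Such an array is
{\em centered} if $\sum_i p_iE_{ij} = \sum_j q_jE_{ij} = 0$ for all $M,N$.
Subtracting first the $p$-averages and then the $q$-averages turns any $E$
into a centered array $E^\circ$. For instance $1^\circ = 0$ and
$t^\circ = t - 1/n$.

Let $\|E\|_*$ be the infimum of $\max\|X_i\|\cdot\max\|Y_j\|$ over all
representations of $E_{ij}$ as the scalar product of vectors $X_i = X_i^M$ and
$Y_j = Y_j^N$ in a real Hilbert space. This is a norm, and
$\|E^\circ\|_* \le 4\|E\|_*$.

\begin{lemma}\label{lem:Groth}
If $E$ is centered and $\|E\|_* < 1/8$, then $p_iq_j(1+E_{ij})$ is local.
\end{lemma}

\bepr
The real Grothendieck constant is smaller than $2$ \cite{Kri}. In dual form,
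this means that every array of norm at most $1/2$ is a convex combination of
arrays $(\epsilon_i\epsilon'_j)$ with $\epsilon_i,\epsilon_j' = \pm1$. Thus
$4E_{ij} = \E[\epsilon_i\epsilon_j']$ for some random signs. We multiply them
all by one independent fair sign, so that they have mean zero. The responses
\[
  f(i|M) = p_i\Bigl(1 + \frac12\Bigl(\epsilon_i - \sum_k p_k\epsilon_k\Bigr)\Bigr)~,
  \qquad
  f'(j|N) = q_j\Bigl(1 + \frac12\Bigl(\epsilon'_j - \sum_k q_k\epsilon'_k\Bigr)\Bigr)
\]
are probability distributions, and
$\E[f(i|M)f'(j|N)] = p_iq_j(1+E^\circ_{ij}) = p_iq_j(1+E_{ij})$.
\enpr

Let $G$ be a random $2\times n$ complex matrix with law $\gamma$. If $u,v$ are
unit vectors, the pair $(Gu,Gv)$ in $\C^2\times\C^2$ is distributed as
$(g,g_s)$ with $s = \langle v,u\rangle$. The next lemma turns functions of
$Gu_i$ into admissible responses. The additive normalization is the one used
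by Barrett \cite{Bar}.

\begin{lemma}\label{lem:normal}
Fix $\delta \in (0,1)$. Let $a,b : \C^2 \to [0,n^{1-\delta}]$ be random
functions, independent of $G$, such that $\int a\dd\gamma \le 1$ and
$\int b\dd\gamma \le 1$. Put $K_{ij} = \E[a(Gu_i)b(Gv_j)]$. For large $n$,
there is a centered array $E$ such that
\[
  p_iq_j\bigl(1 + (1+2\delta)^{-2}K^\circ_{ij} + E_{ij}\bigr)
\]
is local, and $\|E\|_* \to 0$ as $n \to \infty$ at a rate depending only on
$\delta$.
\end{lemma}

\bepr
We use the geometric Brascamp--Lieb inequality \cite{Bth}: if $\Pi_i$ are
orthogonal projections and $c_i>0$ satisfy $\sum c_i\Pi_i = I$, then
$\E\prod\phi_i(\Pi_iG)^{c_i} \le \prod(\E\,\phi_i(\Pi_iG))^{c_i}$ for all
nonnegative $\phi_i$. Conditionally on $a$, we take $\Pi_iG = Gu_iu_i^*$,
$c_i = np_i$, and $\phi_i = (1+\delta)^{a(Gu_i)/n^{1-\delta}}$. By convexity
$\E\phi_i \le 1+\delta n^{\delta-1}$. Hence $Z = \sum_i p_i\,a(Gu_i)$ satisfies
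$\E(1+\delta)^{n^\delta Z} \le e^{\delta n^\delta}$, and
\[
  {\mathbb P}(Z > 1+\delta) \,\le\, \epsilon_n := e^{-c_\delta n^\delta}~,
  \qquad c_\delta = (1+\delta)\log(1+\delta)-\delta > 0~.
\]
Let $\xi_i = a(Gu_i)-Z$, so that $\E\xi_i = 0$ and $|\xi_i| \le n$. With
$\chi = \mathbf 1_{\{Z\le1+\delta\}}$, we set $X_i = \chi\xi_i - \E[\chi\xi_i]$.
Then
\[
  \sum_i p_iX_i = 0~, \quad \E X_i = 0~, \quad
  X_i \ge -1-\delta-n\epsilon_n~, \quad
  \|X_i-\xi_i\|_{L^2} \le n\sqrt{\epsilon_n}~.
\]
For large $n$, the formula $f(i|M) = p_i(1+X_i/(1+2\delta))$ thus defines a
probability distribution. We define $\xi'_j$, $Y_j$ and $f'(j|N)$ in the same
way from $b$. The resulting probabilities are
$p_iq_j(1+(1+2\delta)^{-2}\E[X_iY_j])$. Now $\E[\xi_i\xi_j'] = K^\circ_{ij}$,
and the centered array $\E[X_iY_j]-\E[\xi_i\xi_j']$ has norm at most
$2n^2\sqrt{\epsilon_n}$.
\enpr

\subsection{Balanced responses}

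\noindent{\bf Proof of Theorem~\ref{th:local}.}
Fix $\delta \in (0,1/2)$. We put $L = \log n$, $\kappa = 2(1-2\delta)L$,
$r = 1-\delta$, and we denote by $C$ various constants depending only on
$\delta$. On $\C^2$, consider the point $x_0 = (\sqrt{2\kappa},0)$ and the
probability measure $\mathrm{d}\nu = \frac12|y_1|^2\dd\gamma$. Since
$\KK_s(x_0,\cdot)\gamma$ is the law of $sx_0+\sqrt{1-|s|^2}\,g'$, we have
\begin{equation}\label{eq:base}
  \int\KK_s(x_0,y)\dd\nu(y) \,=\, 1 + (\kappa-1)|s|^2~.
\end{equation}
This has the form required by \eqref{eq:target}. However, the function
$\KK_r(x_0,\cdot)$ takes values as large as $e^\kappa = n^{2-4\delta}$, which
is too much for Lemma~\ref{lem:normal}. We therefore move the pair $(x_0,y)$
within its fiber for the numerical map. Let
\[
  S = \kappa + \tfrac12|y|^2~, \quad \zeta = \langle y,x_0\rangle~, \qquad
  x' = (\sqrt S,0)~, \quad
  y' = \Bigl(\frac{\zeta}{\sqrt S},\sqrt{S-\frac{|\zeta|^2}{S}}\Bigr)~.
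\]
This makes sense because $|\zeta| \le S$. We have
$|x'|^2 = |y'|^2 = \frac12(|x_0|^2+|y|^2)$ and
$\langle y',x'\rangle = \langle y,x_0\rangle$, hence
\begin{equation}\label{eq:fiber}
  \KK_s(x',y') \,=\, \KK_s(x_0,y) \qquad \hbox{for all } |s|<1~.
\end{equation}

Let $\nu'$ be the uniform probability on the ball $\{|y| \le L\}$ of $\C^2$,
and let $\bar\nu = (1-\delta)\nu+\delta\nu'$. Denote by $w$ the density of
$(1-\delta)\mathbf 1_{\{|y|\le L\}}\nu$ with respect to $\bar\nu$. Then
$w \le 1$, and comparison with $\delta\nu'$ gives
$w(y) \le CL^6e^{-|y|^2/2}$. We draw $y$ according to $\bar\nu$ and set
\[
  a \,=\, \sqrt{w(y)}\;\KK_r(x',\cdot)~, \qquad
  b \,=\, \sqrt{w(y)}\;\KK_r(y',\cdot)~.
\]
Both functions have integral at most $1$. By \eqref{eq:semi}, they are bounded
by
\[
  C\sqrt{w(y)}\,e^{\kappa/2+|y|^2/4} \,\le\, CL^3n^{1-2\delta}
  \,\le\, n^{1-\delta}
\]
when $n$ is large. Writing $s = \langle v_j,u_i\rangle$ and using
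\eqref{eq:semi}, \eqref{eq:fiber} and \eqref{eq:base}, we obtain
\[
  K_{ij} \,=\, (1-\delta)\int_{|y|\le L}\KK_{r^2s}(x_0,y)\dd\nu(y)
  \,=\, (1-\delta)\bigl(1 + r^4(\kappa-1)t_{ij} - T_{ij}\bigr)~,
\]
where $T_{ij} = \E[\KK_{r^2}(x_0,Gu_i)\,\tau(Gv_j)]$ and
$\tau(y) = \frac12|y_1|^2\mathbf 1_{\{|y|>L\}}$. The tail is harmless, since
$\|T\|_* \le Ce^\kappa\|\tau\|_{L^2(\gamma)} \le Cn^2e^{-L^2/8}$.

By Lemma~\ref{lem:normal}, the collection
$p_iq_j(1+\Lambda(t_{ij}-1/n)+E_{ij})$ is local, where
\[
  \Lambda \,=\, (1+2\delta)^{-2}(1-\delta)^5(\kappa-1)
\]
and $E$ is a centered array with $\|E\|_* \to 0$. By Lemma~\ref{lem:Groth},
the collection $p_iq_j(1-\frac{1-\delta}{\delta}E_{ij})$ is also local for
large $n$. Mixing the two with weights $1-\delta$ and $\delta$ removes $E$ and
gives exactly \eqref{eq:target}, with $\eta n = (1-\delta)\Lambda$. We
conclude by letting $n\to\infty$ and then $\delta\to0$.
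\enpr

\section{The structure of measures with bounded density}\label{s:regular}

In this section the complex structure plays no role. All measures $\mu,\nu$
live on a real Euclidean space and are dominated by a multiple of the standard
Gaussian measure $\gamma$. {\em No constant depends on the dimension.}

We denote by $m_\mu$ and $\Sigma_\mu$ the mean and the covariance matrix of a
probability measure $\mu$, and we put $R_\mu = \Sigma_\mu-I$. Let
$D(\cdot|\cdot)$ be the relative entropy and $h(t) = t-\log(1+t)$. Among all
measures with given mean and covariance, the Gaussian one has the least
entropy relative to any fixed Gaussian measure. In particular,
\begin{equation}\label{eq:entropy}
  |m_\mu|^2 + \Tr h(R_\mu) \,\le\, 2D(\mu|\gamma)~,
\end{equation}
and the right-hand side is at most $2L$ if $\mu \le e^L\gamma$.

\subsection{A decomposition formula}

Let $\Gamma_\mu$ be the Gaussian measure with mean $m_\mu$ and covariance
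$I+\Sigma_\mu$, and define
\[
  J(\nu|\mu) \,=\, \tfrac12|m_\nu-m_\mu|^2 + D(\Gamma_\nu|\Gamma_\mu) \,\ge\, 0~.
\]
We say that $\mu$ is {\em $\lambda$-regular} if $J(\nu|\mu) \le \lambda(1+r)$
for all $r \ge 0$ and all probability measures $\nu \le e^r\mu$. The measure
$\gamma$ is $2$-regular. Indeed $\frac12|m_\nu|^2 \le D(\nu|\gamma)$, and
$D(\Gamma_\nu|\Gamma_\gamma) \le D(\nu*\gamma|\gamma*\gamma) \le D(\nu|\gamma)$.

We shall twice use the following elementary fact, where $j \ge 1$ and
$r_0 \ge 0$. Suppose that $|\int\phi\dd\nu| \le (r+r_0)^{j/2}$ for all
$r \ge 1$ and all probability measures $\nu \le e^r\mu$. Then each of the two
events $\{\pm\phi > (r+r_0)^{j/2}\}$ has measure less than $e^{-r}$, since
otherwise we could condition on it. Integrating these tails gives
\begin{equation}\label{eq:tail}
  \|\phi\|_{L^p(\mu)} \,\le\, C_j(p+r_0)^{j/2}~, \qquad p \ge 2~.
\end{equation}

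\begin{lemma}\label{lem:basic}
If $\mu$ is $\lambda$-regular, there is a constant $C = C(\lambda)$ such that:\\
1) $\|\Sigma_\mu\|_\op \le C$;\\
2) $|m_\nu-m_\mu|^2 + \|\Sigma_\nu-\Sigma_\mu\| \le Cr$ whenever
$\nu \le e^r\mu$ and $r \ge 1$;\\
3) $\|R_\mu\|^2 \le CL$ if $\mu \le e^L\gamma$.
\end{lemma}

\bepr
The bound on $m_\nu-m_\mu$ is part of the definition. Applying \eqref{eq:tail}
to linear functions of $x-m_\mu$, we deduce 1). Next,
$2D(\Gamma_\nu|\Gamma_\mu) \ge \Tr h(B)$, where
$B = (I+\Sigma_\mu)^{-1/2}(\Sigma_\nu-\Sigma_\mu)(I+\Sigma_\mu)^{-1/2}$. Since
$h(t) \ge \frac14\min(t^2,|t|)$, we get $\|B\| \le Cr$, and 2) follows from
1). The same bound on $h$, together with 1) and \eqref{eq:entropy}, gives 3).
\enpr

The next lemma shows that regularity can be achieved at a small cost in
entropy. Decompositions into concentrated pieces appear in the work of Austin
\cite{Aus} and Eldan \cite{Eld}, and the greedy extraction below is in the
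spirit of \cite{Aus,GPW}. The version we need controls covariances as well as
means, and can be applied again to its own output.

\begin{lemma}\label{lem:decomp}
Let $\mu$ be $\lambda$-regular, let $\nu \le e^r\mu$ be a probability measure,
and let $0<\delta<1$. Then
\[
  \nu \,=\, \int_0^\infty \nu_\tau\,e^{-\tau}\dd\tau~, \qquad \hbox{with}\quad
  \nu_\tau \,\le\, \exp\Bigl(\frac{1+r+\tau}{1-\delta}\Bigr)\mu~,
\]
where $\tau\mapsto\nu_\tau$ is piecewise constant and each $\nu_\tau$ is a
$(\lambda/\delta)$-regular probability measure.
\end{lemma}

\bepr
For a nonzero positive measure $\beta$, we write $|\beta|$ for its mass and
$\bar\beta = \beta/|\beta|$. Given a nonzero measure $\beta_0 \le \mu$, we
maximize
\[
  \Psi(\beta) \,=\, \epsilon J(\bar\beta|\mu) + \log|\beta|~, \qquad
  \epsilon = \delta/\lambda~,
\]
over all nonzero $\beta$ with $0\le\beta\le\beta_0$. Regularity gives
$\Psi(\beta) \le \delta + (1-\delta)\log|\beta|$, which tends to $-\infty$ as
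$|\beta| \to 0$. Moreover $\Psi$ is a continuous function of finitely many
moments of $\beta$. By weak-$*$ compactness in $L^\infty(\beta_0)$, there is a
maximizer $\beta$. From $\Psi(\beta) \ge \Psi(\beta_0) \ge \log|\beta_0|$ we get
\begin{equation}\label{eq:mass}
  \log\frac{1}{|\beta|} \,\le\,
  \frac{1}{1-\delta}\Bigl(1+\log\frac{1}{|\beta_0|}\Bigr)~.
\end{equation}

We claim that $\bar\beta$ is $(1/\epsilon)$-regular. There is a polynomial
$\phi$ of degree at most two, with $\int\phi\dd\bar\beta = 0$, such that
\begin{equation}\label{eq:three}
  J(\nu'|\mu) \,=\, J(\bar\beta|\mu) + J(\nu'|\bar\beta) + \int\phi\dd\nu'
\end{equation}
for all probability measures $\nu'$. Indeed,
$|m_{\nu'}-m_\mu|^2-|m_{\nu'}-m_{\bar\beta}|^2$ is affine in $m_{\nu'}$, while
$D(\Gamma_{\nu'}|\Gamma_\mu)-D(\Gamma_{\nu'}|\Gamma_{\bar\beta})$ is the
integral of a fixed quadratic polynomial against $\Gamma_{\nu'}$, hence
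against $\nu'*\gamma$.

Now let $\nu' \le e^{r'}\bar\beta$. For small $t>0$, the measure
$\beta-t|\beta|\nu'$ is a competitor. By \eqref{eq:three} and the positivity
of $J$,
\[
  \log(1-t) - \frac{\epsilon t}{1-t}\int\phi\dd\nu' \,\le\, 0~,
\]
so that $\epsilon\int\phi\dd\nu' \ge -1$. The measure $e^{-r'}|\beta|\nu'$ is
another competitor, and it gives
$\epsilon J(\nu'|\bar\beta)+\epsilon\int\phi\dd\nu' \le r'$. Hence
$\epsilon J(\nu'|\bar\beta) \le 1+r'$, as claimed.

We start from $\beta_0 = e^{-r}\nu$, remove the maximizer, and repeat the
construction on the remainder. By \eqref{eq:mass}, the mass of the remainder
tends to zero. We obtain a finite or countable sum $\nu = \sum_k w_k\nu^{(k)}$
of $(\lambda/\delta)$-regular probability measures, with
\[
  \nu^{(k)} \,\le\, \exp\Bigl(\frac{1+r+\log(1/\bar w_k)}{1-\delta}\Bigr)\mu~,
  \qquad \bar w_k = \sum_{l\ge k}w_l~.
\]
It remains to put $\nu_\tau = \nu^{(k)}$ when $\bar w_{k+1}<e^{-\tau}\le\bar w_k$.
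\enpr

\subsection{Wick moments}

For a probability measure $\mu$, we consider the series
\[
  W^\mu(x) \,=\, \exp\Bigl(z\cdot(x-m_\mu) - \tfrac12\,z\cdot\Sigma_\mu z\Bigr)~.
\]
If $\mu$ is Gaussian, Wick's rule says that $\int W_j^\mu\dd\mu = 0$ for all
$j \ge 1$. We show that these integrals remain small for regular measures. Let
$\alpha_0 = \alpha_1 = 0$ and $\alpha_j = \frac12-\frac{1}{j(j-1)}$ for
$j \ge 2$. This sequence is nondecreasing, and
\begin{equation}\label{eq:alpha}
  (j+1)\alpha_{j+1} \,=\, 1+(j-1)\alpha_j~, \qquad j \ge 2~.
\end{equation}

\begin{prop}\label{prop:Wick}
Let $L \ge 1$, and let $\mu \le e^L\gamma$ be $\lambda$-regular. For all
$j \ge 0$, $P \in \PP_j$ and $p \ge 2$,
\begin{equation}\label{eq:Bj}
  \|(W_j^\mu|P)\|_{L^p(\mu)} \,\le\, C(j,\lambda)\,(p+L^{\alpha_j})^{j/2}\,\|P\|~.
\end{equation}
\end{prop}

What matters later is the strict inequality $\alpha_j<1/2$. For fixed $p$ and
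$j \ge 1$ the right-hand side is $o(L^{j/4})\|P\|$, whereas \eqref{eq:crude}
is of order $L^{j/2}$.

\medskip\noindent{\bf Proof of Proposition~\ref{prop:Wick}.}
Along with \eqref{eq:Bj}, we prove that
\begin{equation}\label{eq:Aj}
  \Bigl\|\int W_j^\mu\dd\mu\Bigr\| \,\le\, C(j,\lambda)\,L^{j\alpha_j/2}~.
\end{equation}
We argue by induction on $j$, for all $\lambda$ and $L$ at once. Estimate
\eqref{eq:Aj} is clear for $j \le 2$, as the integral equals $1$ if $j=0$ and
vanishes if $j=1,2$. Estimate \eqref{eq:Bj} is trivial for $j=0$.

\smallskip\noindent{\bf 1.} {\em If \eqref{eq:Aj} holds up to order $j$, then
\eqref{eq:Bj} holds at order $j$.} Let $\nu \le e^r\mu$ with $r \ge 1$, and
apply Lemma~\ref{lem:decomp} with $\delta = 1/2$. Each piece $\nu_\tau$ is
$2\lambda$-regular, and $\nu_\tau \le e^{r'}\mu \le e^{L+r'}\gamma$ with
$r' = 2(1+r+\tau)$. We have
\[
  W^\mu(x) \,=\, W^{\nu_\tau}(x)\,\exp\Bigl(z\cdot(m_{\nu_\tau}-m_\mu)
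  + \tfrac12\,z\cdot(\Sigma_{\nu_\tau}-\Sigma_\mu)z\Bigr)~.
\]
By Lemma~\ref{lem:basic}, the part of degree $i$ of the last factor has norm
at most $C(r')^{i/2}$. By \eqref{eq:Aj}, for $i \le j$,
\[
  \Bigl\|\int W_i^{\nu_\tau}\dd\nu_\tau\Bigr\| \,\le\, C(L+r')^{i\alpha_i/2}
  \,\le\, C(r'+L^{\alpha_j})^{i/2}~.
\]
Hence $\|\int W^\mu_j\dd\nu_\tau\| \le C(r'+L^{\alpha_j})^{j/2}$. Integrating
in $\tau$ gives $\|\int W_j^\mu\dd\nu\| \le C(r+L^{\alpha_j})^{j/2}$, and
\eqref{eq:Bj} follows from \eqref{eq:tail}.

\smallskip\noindent{\bf 2.} {\em If \eqref{eq:Bj} holds up to order $j \ge 2$,
then \eqref{eq:Aj} holds at order $j+1$.} We drop the index $\mu$. Let $X$ and
$g$ be independent with laws $\mu$ and $\gamma$, and put
\[
  Y = X+g~, \qquad \xi = \E[X-g\,|\,Y]-m~, \qquad
  V = W(X)H(g) = e^{z\cdot(Y-m)-\frac12 z\cdot(I+\Sigma)z}~.
\]
Then $\E V = \E W(X)$, and $\E[gV] = z\,\E V$ by Gaussian integration by parts.
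Since $V$ is a function of $Y$ and $Y-m = (X-g-m)+2g$, we find
\[
  z\cdot\nabla_z\E V \,=\, \E\bigl[\bigl(z\cdot(Y-m)-z\cdot(I+\Sigma)z\bigr)V\bigr]
  \,=\, \E[(z\cdot\xi)V] - (z\cdot Rz)\,\E V~.
\]
In degree $j+1$, this gives
\begin{equation}\label{eq:recur}
  (j+1)\,\|\E W_{j+1}(X)\| \,\le\, \|\E[\xi\otimes V_j]\|
  + \|R\|\,\|\E W_{j-1}(X)\|~.
\end{equation}
The square of the last term is at most $CL^{1+(j-1)\alpha_j}$, by
Lemma~\ref{lem:basic} and \eqref{eq:Bj}. In view of \eqref{eq:alpha}, it
remains to prove the same bound for $\|\E[\xi\otimes V_j]\|^2$.

We first estimate $\xi$. It is centered, and its covariance is at most that of
$X-g$, which is $I+\Sigma \le CI$. By rotation invariance, the law of
$2^{-1/2}(X+g,X-g)$ is at most $e^L\gamma\otimes\gamma$. By the chain rule,
the conditional law of the second component given the first has relative
entropy at most $L$ on average. Applying \eqref{eq:entropy} to this
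conditional law, we get $\E|\xi|^2 \le 4L$.

We next estimate $V_j = \sum_{i\le j}W_i(X)H_{j-i}(g)$. If $P \in \PP_j$ has
norm one, then
\[
  (W_i(X)H_{j-i}(g)\,|\,P) \,=\, (H_{j-i}(g)\,|\,TW_i(X))~,
\]
where $T:\PP_i\to\PP_{j-i}$ is the contraction with the tensor $P$, and has
Hilbert--Schmidt norm one. We expand $\|TW_i(X)\|^2$ in an orthonormal basis
and use the triangle inequality in $L^{p/2}$. By \eqref{eq:Bj}, the $L^p$ norm
of $\|TW_i(X)\|$ is then at most $C(p+L^{\alpha_i})^{i/2}$. Applying
\eqref{eq:Nelson} conditionally on $X$, we obtain
\begin{equation}\label{eq:weakV}
  \|(V_j|P)\|_{L^p} \,\le\, C(p+L^{\alpha_j})^{j/2}~.
\end{equation}

Let $\beta_1\ge\beta_2\ge\dots$ be the eigenvalues of $\E[V_j\otimes V_j]$,
completed with zeros, and take $p = \lceil L^{\alpha_j}\rceil+1$. The unit
sphere of the span of the first $p$ eigenvectors has a $\frac12$-net
$\mathcal N$ with at most $5^p$ points. By \eqref{eq:weakV},
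\[
  \sum_{l\le p}\beta_l \,\le\, 4\,\E\max_{P\in\mathcal N}(V_j|P)^2
  \,\le\, 100\max_{P\in\mathcal N}\|(V_j|P)\|_{L^p}^2 \,\le\, CL^{j\alpha_j}~.
\]
The nonzero coordinates of $V_j$ in the eigenbasis have the form
$\sqrt{\beta_l}\,\phi_l$, where the random variables $\phi_l$ are orthonormal.
Our bounds on $\xi$ and Bessel's inequality give $|\E[\xi\phi_l]|^2 \le C$ and
$\sum_l|\E[\xi\phi_l]|^2 \le 4L$. Therefore
\[
  \|\E[\xi\otimes V_j]\|^2 \,=\, \sum_l\beta_l\,|\E[\xi\phi_l]|^2
  \,\le\, \Bigl(C+\frac{4L}{p}\Bigr)\sum_{l\le p}\beta_l
  \,\le\, CL^{1+(j-1)\alpha_j}~.
\]
This completes the induction.
\enpr

\section{The planar measure and its Radon transform}\label{s:Radon}

We return to $\C^n$. Given $L \ge 1$ and a real polynomial $Q$ on
$\C\simeq\R^2$, we define
\begin{equation}\label{def:M}
  \MM_{\mu\nu}(Q) \,=\, Q(\nabla_\sigma)\Bigl[e^{2|\sigma|^2}
  K_{\mu\nu}\bigl(\sigma/\sqrt L\bigr)\Bigr]_{\sigma=0}~.
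\end{equation}
If the bracket were the Laplace transform $\E\,e^{\sigma\cdot Z}$ of a complex
random variable $Z$, then $\MM_{\mu\nu}(Q)$ would equal $\E\,Q(Z)$. For
regular measures this is asymptotically true.

\begin{prop}\label{prop:Radon}
Let $\mu,\nu \le e^L\gamma$ be $\lambda$-regular probability measures on
$\C^n$. There is a complex random variable $Z$, with moments of all orders,
such that for every real polynomial $Q$ of degree at most $2k$,
\begin{equation}\label{eq:approx}
  |\MM_{\mu\nu}(Q)-\E\,Q(Z)| \,\le\, \epsilon(L)\,(1+|\E Z|^2)^k~.
\end{equation}
The function $\epsilon$ depends only on $\lambda$, $k$ and $Q$, and
$\epsilon(L)\to0$ as $L\to\infty$.
\end{prop}

Jensen's inequality gives $\E(1+|Z|^2)^k \ge (1+|\E Z|^2)^k$, and we deduce:

\begin{cor}\label{cor:pos}
Let $Q$ have degree $2k$ and satisfy $Q(\zeta) \ge c_0(1+|\zeta|^2)^k$ on
$\C$, with $c_0>0$. If $L \ge L_0(\lambda,Q)$, then $\MM_{\mu\nu}(Q) \ge 0$
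for all $\lambda$-regular probability measures $\mu,\nu \le e^L\gamma$.
\end{cor}

\noindent{\bf Proof of Proposition~\ref{prop:Radon}.}
Let $X,Y$ be independent with laws $\mu,\nu$. We write $m,\Sigma,R$ and
$m',\Sigma',R'$ for the parameters of $\mu$ and $\nu$, and we put
$\tilde X = X-m$, $\tilde Y = Y-m'$, $\hat m = m/\sqrt L$,
$\hat m' = m'/\sqrt L$. By \eqref{eq:entropy}, $|\hat m|$ and $|\hat m'|$ are
at most $\sqrt2$. All series below are formal. The symbols $O$ and $o$ refer
to $L\to\infty$, apply to each coefficient separately, and are uniform in
$n,\mu,\nu$ for fixed $\lambda$.

\smallskip\noindent{\bf 1.} ({\em One direction}) Let $t$ be real and
$s = t/\sqrt L$. We write $F_\mu = e^{z\cdot m}\tilde F_\mu$ and
$F_\nu = e^{z\cdot m'}\tilde F_\nu$. Commuting these exponentials with the
differential operator in \eqref{def:pair}, we get from \eqref{eq:Hermite}
\begin{equation}\label{eq:shift}
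  K_{\mu\nu}(s) \,=\, e^{s\,m\cdot m'}\,
  \bigl[\tilde F_\mu(\cdot+t\hat m'),\,\tilde F_\nu(\cdot+t\hat m)\bigr]_s~.
\end{equation}
The definitions of $F_\mu$ and $W^\mu$ give
\[
  \tilde F_\mu(z+t\hat m') \,=\, e^{\frac12z\cdot Rz}\;
  e^{-t\,z\cdot\hat m'}\;e^{-\frac12t^2|\hat m'|^2}\;
  \E\bigl[e^{t\,\hat m'\cdot\tilde X}\,W^\mu(X)\bigr]~.
\]

Call a series in $(t,z)$ {\em bounded} if, for all $l$ and $j$, the
coefficient of $t^l$ in its part of degree $j$ in $z$ has norm $O(L^{j/4})$.
Call it {\em negligible} if these norms are $o(L^{j/4})$. Bounded series form
an algebra, in which negligible series form an ideal. Since $s^j = t^jL^{-j/2}$,
the bracket $[\cdot,\cdot]_s$ of a bounded series with a negligible one is
$o(1)$.

By Lemma~\ref{lem:basic}, the series $e^{z\cdot Rz/2}$ is bounded, and
$e^{-tz\cdot\hat m'}-1$ is clearly negligible. By the Cauchy--Schwarz
inequality and Proposition~\ref{prop:Wick}, used at orders $1$ and $j$,
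\[
  \bigl\|\E[(\hat m'\cdot\tilde X)^l\,W^\mu_j(X)]\bigr\| \,=\, O(L^{j\alpha_j/2})~.
\]
This is $O(1)$ if $j=0$ and $o(L^{j/4})$ if $j \ge 1$. Up to a negligible
series, $\tilde F_\mu(z+t\hat m')$ is therefore equal to
$e^{z\cdot Rz/2}\,e^{-t^2|\hat m'|^2/2}\,\E\,e^{t\hat m'\cdot\tilde X}$. The
same holds with the roles of $\mu$ and $\nu$ exchanged. We now use the
classical identity
\[
  \bigl[e^{z\cdot Rz/2},e^{z\cdot R'z/2}\bigr]_s \,=\, \det(I-s^2RR')^{-1/2}
  \,=\, \exp\Bigl(\sum_{l\ge1}\frac{t^{2l}}{2l\,L^l}\Tr\,(RR')^l\Bigr)~.
\]
(For positive $R,R'$ it is a Gaussian integral, and its coefficients are
polynomials in $R,R'$.) Lemma~\ref{lem:basic} gives $\Tr\,(RR')^l = O(L)$, so
the terms with $l \ge 2$ are $o(1)$. Returning to \eqref{eq:shift}, we obtain
\begin{equation}\label{eq:onedir}
  e^{-s\,m\cdot m'}\,e^{2t^2}K_{\mu\nu}(s) \,=\,
  e^{vt^2/2}\;\E\,e^{t(\hat m'\cdot\tilde X+\hat m\cdot\tilde Y)} + o(1)~,
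\end{equation}
where
\[
  v \,=\, 4 - \frac1L\bigl(|m|^2+|m'|^2-\Tr(RR')\bigr)~.
\]

\smallskip\noindent{\bf 2.} ({\em Positivity of the variance}) The eigenvalues
of $\Sigma\Sigma'$ are positive, hence
\[
  \Tr(RR')+\Tr h(R)+\Tr h(R') \,=\,
  \Tr(\Sigma\Sigma'-I)-\log\det(\Sigma\Sigma') \,\ge\, 0~.
\]
Together with \eqref{eq:entropy}, this gives $|m|^2+|m'|^2-\Tr(RR') \le 4L$,
that is, $v \ge 0$. This step dictates the factor $e^{2|\sigma|^2}$ in
\eqref{def:M}, and thus the constant in \eqref{eq:main}.

\smallskip\noindent{\bf 3.} ({\em Reconstruction}) We apply the above to the
law of $e^{i\theta}X$, which satisfies the same assumptions as $\mu$. The
matrix $R$ is replaced with $O_\theta RO_\theta^\top$, where $O_\theta$ is the
real matrix of the multiplication by $e^{i\theta}$. The resulting number
$v(\theta)$ is thus a nonnegative quadratic form in $(\cos\theta,\sin\theta)$.
It is the variance of $\Re(e^{-i\theta}\Xi)$ for some centered Gaussian vector
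$\Xi$ in $\C \simeq \R^2$, which we take independent of $X,Y$. Let
\[
  Z \,=\, \zeta_0 + \langle\hat m',\tilde X\rangle
  + \langle\tilde Y,\hat m\rangle + \Xi~, \qquad
  \zeta_0 = \frac{\langle m',m\rangle}{\sqrt L} = \E Z~.
\]
Then \eqref{eq:onedir} becomes, for every $\theta$,
\[
  e^{-t\Re(e^{-i\theta}\zeta_0)}\,e^{2t^2}K_{\mu\nu}\bigl(te^{i\theta}/\sqrt L\bigr)
  \,=\, \E\,e^{t\Re(e^{-i\theta}(Z-\zeta_0))} + o(1)~.
\]
Comparing the coefficients of $t^j$, we find that
$\MM_{\mu\nu}(Q)-\E\,Q(Z) = o(1)$ for the polynomials
$Q(\zeta) = (\Re(e^{-i\theta}(\zeta-\zeta_0)))^j$. Each monomial of degree $j$
in the coordinates of $\zeta-\zeta_0$ is a fixed linear combination of $j+1$
such polynomials. Finally, the Taylor coefficients at $\zeta_0$ of a given
polynomial of degree at most $2k$ are $O((1+|\zeta_0|^2)^k)$, and
\eqref{eq:approx} follows.
\enpr

\section{Violation of Bell inequalities}\label{s:Bell}

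\subsection{The sharp constant}

We can now prove the upper bound in \eqref{eq:main}.

\begin{thm}\label{th:nonlocal}
One has $\limsup_{n\to\infty} n\,\eta_n^\proj/\log n \le 2$.
\end{thm}

\bepr
Fix $c>2$ and $\delta\in(0,1)$, and put
\[
  L \,=\, \frac{1+2\delta}{1-\delta}\,\log n~, \qquad \eta \,=\, \frac{cL}{n}~.
\]
It suffices to show that $\eta>\eta_n^\proj$ when $n$ is large.

\smallskip\noindent{\bf 1.} ({\em The test polynomial}) The function
$(1+c|\sigma|^2)e^{2|\sigma|^2}$ is the Laplace transform of the signed density
\begin{equation}\label{def:fc}
  f_c(\zeta) \,=\, (1+c\Delta)\frac{e^{-|\zeta|^2/8}}{8\pi} \,=\,
  \frac{1}{8\pi}\Bigl(1-\frac c2+\frac{c|\zeta|^2}{16}\Bigr)e^{-|\zeta|^2/8}~,
\end{equation}
which is negative near the origin. Real polynomials are dense in the space
$L^2$ of the measure $(1+|\zeta|^2)e^{-|\zeta|^2/8}\dd\zeta$. Hence there is
one, say $Q_0$ of degree $k$, with $\int Q_0^2f_c<0$. We fix
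$Q = Q_0^2+c_0(1+|\zeta|^2)^k$, where $c_0>0$ is so small that
$\int Qf_c<0$.

\smallskip\noindent{\bf 2.} ({\em The inequality}) We claim that, for large $n$,
\begin{equation}\label{eq:Bell}
  \MM_{\mu\nu}(Q) \,\ge\, -Cn^{-\delta}(\log n)^{2k}
\end{equation}
for all probability measures $\mu,\nu \le n\gamma$ on $\C^n$, with
$C = C(\delta,Q)$. Indeed, apply Lemma~\ref{lem:decomp} to $\mu$ and to $\nu$,
with the $2$-regular reference measure $\gamma$. By bilinearity,
\[
  \MM_{\mu\nu}(Q) \,=\, \int_0^\infty\!\!\int_0^\infty
  \MM_{\mu_\tau\nu_{\tau'}}(Q)\,e^{-\tau-\tau'}\dd\tau\dd\tau'~.
\]
If $\tau,\tau' \le \delta\log n$, both pieces are $(2/\delta)$-regular and at
most $e^L\gamma$, so the integrand is nonnegative by Corollary~\ref{cor:pos}.
In all cases, \eqref{eq:Hermite} and \eqref{eq:crude}, applied in each
direction $\theta$, give
$|\MM_{\mu_\tau\nu_{\tau'}}(Q)| \le C(\log n+\tau+\tau')^{2k}$. This proves
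\eqref{eq:Bell}.

\smallskip\noindent{\bf 3.} ({\em From a local model to measures}) Suppose that
$\eta \le \eta_n^\proj$. A unitary matrix $U$ defines a projective measurement
in the basis of its columns $U_1,\dots,U_n$. Let $U\mapsto\hat U$ be a
measurable map of the unitary group into itself, with finitely many values and
with $\|U-\hat U\| \le \epsilon$. Take a model \eqref{def:local} for these
finitely many measurements.

Given $\omega$, draw $U$ from the Haar measure, an outcome $i$ with
probability $f_\omega(i|\hat U)$, and an independent radius $\varrho$
distributed as $|g|$. Let $\mu_\omega$ be the law of $\varrho U_i$. For each
fixed $i$ the vector $\varrho U_i$ has law $\gamma$, and $f_\omega \le 1$, so
$\mu_\omega \le n\gamma$. Define $\nu_\omega$ likewise from $f'_\omega$, using
independent copies $U',\varrho'$. For any polynomial $\Phi$,
\[
  \E\iint\Phi\dd\mu_\omega\dd\nu_\omega \,=\, \sum_{i,j}
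  \E\bigl[\Phi(\varrho U_i,\varrho'U'_j)\,P_\eta(i,j|\hat U,\hat U')\bigr]~.
\]
As $\epsilon\to0$ with $n$ fixed, the right-hand side tends to
\[
  \iint\Phi(x,y)\bigl(1-\eta+\eta n\Tr(\Pi_x\Pi_y)\bigr)\dd\gamma(x)\dd\gamma(y)~,
  \qquad \Pi_x = \frac{xx^*}{|x|^2}~.
\]
We choose for $\Phi$ the polynomial
$Q(\nabla_\sigma)[e^{2|\sigma|^2}\KK_{\sigma/\sqrt L}(x,y)]_{\sigma=0}$, whose
integral against $\mu\otimes\nu$ is $\MM_{\mu\nu}(Q)$. Setting
$\Theta(s) = \E\Tr(\Pi_g\Pi_{g_s})$, we deduce from \eqref{eq:Bell} that
\begin{equation}\label{eq:final}
  Q(\nabla_\sigma)\Bigl[e^{2|\sigma|^2}
  \bigl(1-\eta+\eta n\,\Theta(\sigma/\sqrt L)\bigr)\Bigr]_{\sigma=0}
  \,\ge\, -Cn^{-\delta}(\log n)^{2k}~.
\end{equation}

\smallskip\noindent{\bf 4.} ({\em The quantum value}) Since
$\Pi_{e^{i\theta}x} = \Pi_x$, we have $\Theta(s) = \sum_{l\ge0}b_l|s|^{2l}$,
where $b_l$ is the squared $L^2$ norm of the component of $\Pi_g$ in the chaos
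of degree $2l$. Thus $b_l \ge 0$, $\sum b_l = 1$, and $b_0 = 1/n$. The matrix
$gg^*-2I$ lies in the second chaos. Its squared $L^2$ norm is $4n^2$, and its
scalar product with $\Pi_g$ is $2(n-1)$. Hence $b_1 \ge (1-1/n)^2$. It follows
that, coefficient by coefficient,
\[
  1-\eta+\eta n\,\Theta(\sigma/\sqrt L) \,=\,
  1+c\sum_{l\ge1}b_l\,L^{1-l}|\sigma|^{2l}
  \,\xrightarrow[n\to\infty]{}\, 1+c|\sigma|^2~.
\]
The left-hand side of \eqref{eq:final} therefore tends to $\int Qf_c<0$. So
\eqref{eq:final} fails for all large $n$, and $\eta>\eta_n^\proj$.
\enpr

The standard twirling argument extends this conclusion to arbitrary states.

\begin{cor}\label{cor:fid}
Let $\epsilon>0$ and $n \ge n_0(\epsilon)$. Every density matrix $\rho$ on
$\C^n\otimes\C^n$ such that
$\langle\rho\psi,\psi\rangle \ge (2+\epsilon)(\log n)/n$ violates a Bell
inequality with projective measurements. The constant $2$ cannot be lowered,
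even if general measurements are allowed.
\end{cor}

\bepr
The states that are local for projective measurements form a closed convex
set, invariant under conjugation by $U\otimes\bar U$. Averaging these
conjugates of $\rho$ gives $\rho_\eta$ with
$\eta = (n^2\langle\rho\psi,\psi\rangle-1)/(n^2-1)$, which is not local by
Theorem~\ref{th:nonlocal}. The last assertion follows from
Theorem~\ref{th:local}.
\enpr

\subsection{An explicit example}

If one gives up the sharp constant, the right order of magnitude is reached by
a very simple functional. It uses the measurements of the Khot--Vishnoi game,
as in \cite{BRSW}, but with an {\em imaginary} noise parameter.

\begin{prop}\label{prop:LV}
If $n$ is a power of two, then
\begin{equation}\label{eq:explicit}
  LV_n \,\ge\, \frac1e\Bigl(\frac{n-1}{2\log n}-1\Bigr)~, \qquad
  \eta_n^\proj \,\le\, \frac{2(1+e)\log n}{n-1}~.
\end{equation}
As $n\to\infty$ through all integers,
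\[
  \Bigl(\frac{1}{8e}-o(1)\Bigr)\frac{n}{\log n} \,\le\, LV_n \,\le\,
  (1+o(1))\frac{n}{\log n}~.
\]
\end{prop}

\bepr
Let $n$ be a power of two. The rows of the Walsh--Hadamard matrix form a
subgroup $\mathcal H$ of $\{\pm1\}^n$. After division by $\sqrt n$, each coset
$x\mathcal H$ is an orthonormal basis of $\C^n$. It thus defines a projective
measurement, whose outcomes we label by the elements of the coset. With
$\tau^2 = 1/(2\log n)$, let
\[
  B(P) \,=\, \frac{n^2}{4^n}\sum_{x,y\in\{\pm1\}^n}
  \Re\Bigl(\prod_{k=1}^n(1+i\tau x_ky_k)\Bigr)\,
  P(x,y\,|\,x\mathcal H,y\mathcal H)~.
\]
Beckner's inequality \cite{Bec} states that the operator $T$ with kernel
$\prod_k(1+i\tau x_ky_k)$, for the uniform probability on $\{\pm1\}^n$, is a
contraction from $L^p$ to $L^{p/(p-1)}$ when $p = 1+\tau^2 \le 2$.
Deterministic responses select sets $S,S'$ of measure $1/n$, with one point in
each coset. For such responses,
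\[
  |B(P)| \,=\, n^2\,|\Re\langle T\mathbf 1_{S'},\mathbf 1_S\rangle|
  \,\le\, n^{2-2/p} \,\le\, n^{2\tau^2} \,=\, e~.
\]
By convexity, $|B| \le e$ on the local polytope. On the other hand
$n^2P_\eta = 1-\eta+\eta(x\cdot y)^2/n$, and expanding the square gives
$B(P_\eta) = 1-\eta(n-1)\tau^2$. This proves \eqref{eq:explicit}.

For general $n$, we work in a coordinate subspace whose dimension $n'>n/2$ is
a power of two. We complete each measurement with one more outcome, to which
$B$ gives zero weight. The sets $S,S'$ can only become smaller, so the local
bound persists, while $B(P_1)$ is multiplied by $n'/n > 1/2$. This gives the
lower bound on $LV_n$. Finally, with $\eta = \eta_n^\gen$, the identity
$P_1 = \eta^{-1}P_\eta-(\eta^{-1}-1)P_0$ shows that $LV_n \le 2/\eta_n^\gen$,
and Theorem~\ref{th:local} gives the upper bound.
\enpr

\section{Perspectives}\label{s:persp}

Formula \eqref{eq:main} is asymptotic. We have not tracked how the constants
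of Proposition~\ref{prop:Wick} depend on $j$, and the degree of our test
polynomial grows as $c$ decreases to $2$. We therefore obtain no rate of
convergence, and we do not decide whether $\eta_n^\gen = \eta_n^\proj$ for
fixed $n$.

For the largest violation $LV_n$, only the order of magnitude is determined
here. To find the constant, it would be natural to look for a version of
Proposition~\ref{prop:Radon} with bounded test functions in place of
polynomials. Our results also leave open whether a state of local dimension
$n$ that is not maximally entangled can reach a violation of order $n$, which
is the general upper bound \cite{Pal}.

\end{document}
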